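# Soliton resolution for the Boussinesq and KdV equations without weights or genericity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of Boussinesq's water wave equation that stays bounded in $L^2$ resolves into solitons and breathers, with a remainder tending to zero uniformly on the whole line. No spatial weights or spectral assumptions are needed. We also close the transition zones left open in the soliton resolution theorem of Charlier and Lenells. The same method proves soliton resolution for the Korteweg–de Vries equation for every initial datum in $L^2(\mathbb R)$.

## 1. Introduction

We write the Boussinesq equation $u_{TT}=u_{XX}+(u^2)_{XX}+u_{XXXX}$ as $u_T=v_X$, $v_T=(u+u^2+u_{XX})_X$. With $X=2\sqrt3\,x$, $T=4\sqrt3\,t$, $q=4u$ and $r=8v$, it becomes
$$q_t=r_x,\qquad r_t=(4q+q^2+\tfrac13q_{xx})_x.\tag{1.1}$$

### Known results

Deift [D] listed the long-time behavior of this equation for general data as an open problem. Charlier and Lenells [CL1–CL4] treat Schwartz data under three assumptions, stated in full in [CL3, §2.3]:

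- (i) the inverse transmission coefficient $s_{11}$ has finitely many zeros, all simple, nonsingular and off the jump contour;
- (ii) the behavior at the thresholds is generic;
- (iii) the unstable high-frequency modes vanish.

They prove soliton resolution, with precise radiation terms, when $X/T$ stays away from $0,\pm1/\sqrt3,\pm1$. They also describe the fronts $X\mp T=O(T^{1/3})$. The remaining transition zones are left open in [CL4, §1.1].

For KdV, inverse scattering gives asymptotics for data with weighted decay [DVZ, GT]. In unweighted Sobolev spaces, asymptotic stability is known near solitons, in regions moving to the right [MM, MV]. Eckhardt [E] proved uniform resolution for reflectionless $L^1$ data. Remling [R1] showed that limits of spatial translates of an operator are reflectionless, and raised the same question for integrable flows [R2]. Kotani [K] has such a result for special KdV data.

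For the Benjamin–Ono equation, soliton resolution was recently proved from an explicit solution formula [GGM]; see also [GG] and the preprints [PT]. I know of no earlier soliton resolution theorem for KdV or Boussinesq for general unweighted data.

### Solitons and packets

Put $p(\xi)=\xi^3-3\xi$, $z=(x,t)$ and $\theta(z;\xi)=\xi x+\xi^2t$. Write $\lambda=2\sin3\sigma$ with $\sigma=\sigma_1+i\sigma_2$ and $|\sigma_1|\le\pi/6$. The roots of $p(\xi)=\lambda$ are
$$\xi_1=2\sin(\sigma-\tfrac\pi3),\qquad \xi_2=-2\sin\sigma,\qquad \xi_3=2\sin(\sigma+\tfrac\pi3).$$
The parameter set $\mathcal S=(\mathbb C^+\setminus i\mathbb R)\cup\{\lambda\in\mathbb R:|\lambda|>2\}$ corresponds to $\sigma_2>0$, $\sigma_1\ne0$. The *velocity* of $\lambda\in\mathcal S$ is
$$c(\lambda)=\frac{2\cos2\sigma_1\cosh\sigma_2}{\sin\sigma_1},\qquad |c(\lambda)|>2.$$

Choose constants $\gamma_\lambda\neq0$. For nonreal $\lambda$ let $\varphi_\lambda=e^{i\theta(\xi_1)}+\gamma_\lambda e^{i\theta(\xi_3)}$. For real $\lambda$ let $\varphi_\lambda=\gamma_\lambda e^{i\theta(\xi)}$, where $\xi$ is the root in $\mathbb C^+$. For an at most countable set $\Lambda\subset\mathcal S$, define
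$$Q=-2\partial_xK,\qquad K(x,t)=\sup\frac{|\sum c_\lambda\varphi_\lambda(x,t)|^2}{\int_x^\infty|\sum c_\lambda\varphi_\lambda(y,t)|^2dy+\sum_{\lambda\text{ real}}|c_\lambda|^2}.\tag{1.2}$$
The supremum is over nonzero finitely supported $(c_\lambda)_{\lambda\in\Lambda}$. For finite $\Lambda$, this is the classical Gram formula for multisolitons:
$$Q=2\partial_x^2\log\det\Big(\delta_{\lambda\lambda'}1_{\mathbb R}(\lambda)+\int_x^\infty\varphi_\lambda\overline{\varphi_{\lambda'}}\,dy\Big).$$
One real parameter gives the $\operatorname{sech}^2$ soliton, and one nonreal parameter gives the breather. We call $Q$ a *packet* if all its parameters have the same velocity. The empty packet is $0$.

### Results

In §3 we define a conserved holomorphic function $a$, a renormalization of $s_{11}$ for $L^2$ coefficients. Its zeros define the *discrete spectrum* $\mathcal Z\subset\mathcal S$. This set may be infinite and may have multiplicities.

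**Theorem A.** *Let $(q,r)\in L^\infty((0,\infty);L^2\times L^2)$ be a real distributional solution of (1.1).*

*(a) Let $t_n\to\infty$ and $x_n\in\mathbb R$. Along a subsequence, $x_n/t_n\to c\in[-\infty,\infty]$, and $q(\cdot+x_n,\cdot+t_n)$ converges in $C^\infty_{\rm loc}(\mathbb R^2)$ to a packet whose parameters lie in $\mathcal Z$ and have velocity $c$.*

*(b) Every sequence $t_n\to\infty$ has a subsequence for which there are at most countably many nonzero packets $Q^l$ and mutually diverging sequences $x_n^l$ with*
$$\lim_{L\to\infty}\limsup_{n\to\infty}\Big\|q(\cdot,t_n)-\sum_{l\le L}Q^l(\cdot-x_n^l,0)\Big\|_{L^\infty(\mathbb R)}=0.$$
*Each $\lambda\in\mathcal Z$ occurs in exactly as many $Q^l$ as its multiplicity.*

*(c) Suppose that the points $\lambda_1,\lambda_2,\dots$ of $\mathcal Z$ are simple and have distinct velocities. Let $Q_k$ be the soliton or breather with parameter $\lambda_k$ and $\gamma=1$. There are functions $x_k(t)$ with $x_k(t)/t\to c(\lambda_k)$, and bounded functions $s_k(t)$, such that*
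$$\lim_{N\to\infty}\limsup_{t\to\infty}\Big\|q(\cdot,t)-\sum_{k\le N}Q_k(\cdot-x_k(t),s_k(t))\Big\|_{L^\infty(\mathbb R)}=0.$$

Since (1.1) is ill-posed, some hypothesis on the solution is necessary. I expect the solutions of Charlier and Lenells to be bounded in $L^2$, but do not prove it. They are treated directly.

**Theorem B.** *Let $u$ be the global solution with Schwartz data satisfying (i)–(iii). Let $c_*\in(1,\infty]$ be the least speed of its solitons and breathers, in the original units. For every $M<c_*$,*
$$\sup_{|X|\le MT}|u(X,T)|\to0\qquad(T\to\infty).$$

This covers all the transition zones, including the expected collisionless shock regions.

**Theorem C.** *Let $q$ solve $q_t+6qq_x+q_{xxx}=0$ with any real datum $q_0\in L^2(\mathbb R)$. Let $-\kappa_1^2<-\kappa_2^2<\cdots$ be the negative eigenvalues of $-\partial_x^2-q_0$. There are functions $x_k(t)$ with $x_k(t)/t\to4\kappa_k^2$ such that*
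$$\lim_{N\to\infty}\limsup_{t\to\infty}\Big\|q(\cdot,t)-\sum_{k\le N}2\kappa_k^2\operatorname{sech}^2\big(\kappa_k(\cdot-x_k(t))\big)\Big\|=0$$
*in the norm $\|f\|=\|e^{-|x|}*f\|_{L^\infty}$. If $q_0\in H^1$, this holds in $L^\infty(\mathbb R)$.*

These theorems give no rate and no formula for the radiation.

### Method

As in [R1], we classify limits of translates. Normal families of Jost functions were used for reflectionless data in [E].

The main new step is a nonlinear Riemann–Lebesgue lemma (§4). Renormalized scattering solutions are bounded in local Hardy spaces, uniformly in $(x,t)$. We can therefore take weak limits in the scattering relations, and the oscillatory terms disappear however rough the scattering data are. Sections 5–7 remove all remaining singularities except simple poles of a single velocity. Sections 8–9 finish Theorem A, and §§10–11 prove Theorems B and C.

## 2. Function theory

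For a disc $D$ centered on $\mathbb R$, let $D^\pm$ be its upper and lower halves. We write $\mathcal H^p$ for Hardy spaces, defined by harmonic majorants, and $\mathcal N^+$ for the Smirnov class [G]. If a bounded sequence in $\mathcal H^2(D^\pm)$ converges locally uniformly, its boundary values converge weakly in $L^2_{\rm loc}(D\cap\mathbb R)$. Put $d(\lambda)=\min(1,|\operatorname{Re}\lambda|,|\operatorname{Im}\lambda|)$.

**(F1)** (Hardy–Littlewood.) If $v\ge0$ is subharmonic in $2D$ and $p_0>0$, then $\sup_Dv^{p_0}\le C|D|^{-1}\int_{2D}v^{p_0}$.

**(F2)** Let $F$ be holomorphic off the coordinate axes. Assume that $\log|F|\le Cd^{-3}$, and that $|F|\ge\frac12$ when $|\operatorname{Re}\lambda|\ge C$ and $|\operatorname{Im}\lambda|\ge1$. Then $|\log|F||^{p_0}$ has uniformly bounded integrals over unit discs, for some $p_0>0$. If $F$ has no zeros, then $|\log|F||+|F'/F|\le C'd^{-k}$. The constants depend only on $C$.

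To see this, join $\lambda$ to the region where $|F|\ge\frac12$ by $O(1+\log(1/d))$ overlapping discs with radii comparable to $d$. Near this chain, $C''d(\lambda)^{-3}-\log|F|$ is nonnegative and superharmonic. Its means over consecutive discs are therefore comparable. So the mean of $|\log|F||$ over the disc at $\lambda$ is $O(d^{-k})$, and both claims follow.

**(F3)** (Carleman.) A function in $\mathcal N^+(D^+)$ and $\mathcal N^+(D^-)$, with equal and integrable boundary values on $D\cap\mathbb R$, is holomorphic in $D$.

**(F4)** Let $F_n\in\mathcal N^+$ converge locally uniformly to $F$. If $bF_n$ is bounded in $\mathcal H^1$ for a fixed bounded holomorphic $b\not\equiv0$, then $F\in\mathcal N^+$. Indeed, replacing $b$ by its outer factor does not change these norms.

## 3. Direct theory

### 3.1 Regularity and the Lax pair

The functions $w_\pm=r\pm q_x/\sqrt3$ satisfy $(\partial_t\mp\partial_x^2/\sqrt3)w_\pm=(4q+q^2)_x$. Use Duhamel's formula on short intervals, forward for $w_+$ and backward for $w_-$. If $q$ and $q^2$ are bounded in $H^s$, then $w_\pm$ are bounded in $H^{s+3/4}$ from a slightly later time on. Starting from $q^2\in L^1\subset H^{-3/4}$, we find that $(q,r)$ is smooth and bounded in every $H^s$ for $t\ge1$.

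We shift time so that this holds for $t\ge0$. All limits of translates with $t_n\to\infty$ are solutions on $\mathbb R^2$ with the same bounds, and this section applies to them too.

With $b=\frac32+\frac34q$ and $\ell=\lambda+\frac34r$, system (1.1) is the compatibility condition of $Y_x=iAY$, $Y_t=iBY$, where
$$A=\begin{pmatrix}0&1&0\\b&0&1\\\ell&b&0\end{pmatrix},\qquad B=\begin{pmatrix}\frac32-\frac q4&0&1\\\ell+\frac i4q_x&3+\frac q2&0\\b^2+\frac14q_{xx}&\ell-\frac i4q_x&\frac32-\frac q4\end{pmatrix}.\tag{3.1}$$
From now on $T(z,z';\lambda)$ denotes the transfer matrix from $z'$ to $z$. It is entire in $\lambda$. Let $J$ be the antidiagonal matrix of ones. Then $T(\bar\lambda)^*JT(\lambda)=J$. If $\psi$ is the first component of $Y$, then
$$\partial_x(Y^*JY)=-2\operatorname{Im}\lambda\,|\psi|^2,\qquad \psi_t=-i(\psi_{xx}+q\psi).\tag{3.2}$$

The free solutions are $e^{i\theta}e(\xi)$ with $e(\xi)=(1,\xi,\xi^2-\frac32)^\top$. The dual rows are $\tilde e(\xi)=e(\xi)^\top J/p'(\xi)$. A subscript $j$ on a function of $\xi$ means evaluation at $\xi_j(\lambda)$.

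Define $\alpha,\beta$, vanishing at the origin, by $d\alpha=q\,dx+r\,dt$ and $d\beta=r\,dx+(4q+q^2+\frac13q_{xx})\,dt$. Put
$$\Theta(z;\xi)=\theta+\frac{2\xi\alpha+\beta}{4(\xi^2-1)}.$$
Direct computation gives
$$\Theta_x=\tilde eAe,\qquad\Theta_t=\tilde eBe+\frac{q^2}{16(\xi^2-1)},\qquad\Theta_1+\Theta_2+\Theta_3=6t.$$
The first derivatives of $\alpha,\beta$ are bounded in $L^2(dx)$. Averaging over an $x$-interval of length $|z-z'|$ gives
$$|\alpha(z)-\alpha(z')|+|\beta(z)-\beta(z')|\le C|z-z'|^{1/2}.\tag{3.3}$$

### 3.2 Jost functions

The next lemma is a quantitative Hartman–Wintner theorem [HW]. For renormalized transmission coefficients of $L^2$ potentials, compare [DK, KV].

**Lemma 3.1.** *Let $h'=i(\Lambda+V-\Lambda_{jj}-V_{jj})h$, with $V\in L^2$ and $\Lambda$ constant and diagonal. Assume $\operatorname{Im}(\Lambda_{kk}-\Lambda_{jj})\ge\gamma>0$ for $k\ne j$, and put $\epsilon=\|V\|_2^2/\gamma$. The forward propagator is bounded by $e^{C\epsilon}$. The solution starting at the $j$th unit vector stays within $C\sqrt\epsilon\,e^{C\epsilon}$ of it. On a forward half-line, every solution tends to a multiple of that vector.*

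*Proof.* Write $h=(h_j,h_\perp)$. Then $|h_j'|\le|V||h_\perp|$. Both $(|h|^2)'$ and $(|h_\perp|^2)'$ are at most $-\gamma|h_\perp|^2+C\gamma^{-1}|V|^2|h|^2$. Apply Gronwall's inequality and Cauchy–Schwarz. ∎

Call a root *top* or *bottom* if its imaginary part is strictly the largest or smallest of the three. For a top root $\xi$, solve leftwards from $e^{-i\Theta}Y=e(\xi)$ at $x=x_0$, and let $x_0\to+\infty$. Lemma 3.1, applied in the basis $(e_k)$, gives a unique solution $e^{i\Theta}f$ of the $x$-equation with $f\to e(\xi)$ at $+\infty$. For a bottom root we normalize at $-\infty$.

The function $f$ is holomorphic in $\xi$ and never zero. It is the limit of the corresponding functions for coefficients truncated to $|x|\le x_0$. The $t$-equation for $e^{-i\Theta}Y$ tends to the free one as $|x|\to\infty$, so it preserves the normalization. Thus $e^{i\Theta}f$ solves both equations.

Put $g(\xi)=f(\bar\xi)^*J/p'(\xi)$. The row $e^{-i\Theta}g$ solves the adjoint system, so
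$$a(\xi)=g(z;\xi)f(z;\xi)$$
is independent of $z$. At the other end of the line, $f\to a(\xi)e(\xi)$. We define $\mathcal Z$ as the set of $p(\xi)$, with multiplicity, where $\xi$ is a top root and $a(\xi)=0$.

Off the axes, $\xi_2$ is top or bottom. Denote the other extreme root by $\xi_o$ and the middle root by $\xi_m$. Then $(o,m)=(3,1)$ for $\operatorname{Re}\lambda<0$, and $(o,m)=(1,3)$ for $\operatorname{Re}\lambda>0$. As in [DTT, CL2], define the middle solutions by cross products:
$$f_m=\varpi\,g_o\times g_2,\qquad g_m=\varpi^{-1}f_o\times f_2,\qquad\varpi=\det(e_o,e_2,e_m).$$
Then $e^{i\Theta_m}f_m$ is a solution and $e^{-i\Theta_m}g_m$ is an adjoint solution. For $j\ne k$ we have $g_jf_k=0$, because the constant $e^{i(\Theta_k-\Theta_j)}g_jf_k$ tends to zero at one end. It follows that $g_mf_m=a_oa_2$. Define
$$M_j(z,z')=\frac{f_j(z)g_j(z')}{g_jf_j},\qquad P_j(z)=M_j(z,z).$$
The $P_j$ are complementary rank-one projections, and
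$$T(z,z')P_j(z')=e^{i(\Theta_j(z)-\Theta_j(z'))}M_j(z,z'),\qquad P_j(\bar\lambda)^*J=JP_j(\lambda).\tag{3.4}$$

In Lemma 3.1 we have $V_{jk}=\frac34(r+(\xi_j+\xi_k)q)/p'(\xi_j)$, and we may take $\gamma=2\sqrt3|\sin\sigma_1\sinh\sigma_2|$. Hence $\epsilon\le Cd^{-2}|\operatorname{Re}\lambda|^{-1}$. So, in the bases $(e_k)$ and $(\tilde e_k)$, the Jost functions are bounded by $\exp(Cd^{-3})$. They tend to their free values as $|\operatorname{Re}\lambda|\to\infty$ with $d=1$. Applying (F2) to $a_2$ and $a_o$ gives, for some $k$ and $p_0>0$,
$$\log^+\big((1+|\lambda|)^{-k}|M_j(z,z';\lambda)|\big)\le w(\lambda),\qquad\sup_{\text{unit discs}}\int w^{p_0}<\infty,\tag{3.5}$$
with $w$ independent of $z,z'$.

**Lemma 3.2.** *Let coefficients $(q_n,r_n)(x)$ be bounded in $H^1$ and converge locally uniformly to $U$. Along a subsequence, $f^n\to sf^U$, $g^n\to\tilde sg^U$ and $a^n\to s\tilde sa^U$, where $s,\tilde s$ are holomorphic functions of $\xi$ alone. In particular $P_j^n\to P_j^U$ off a discrete set.*

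*Proof.* By Montel's theorem and the differential equation, $f_j^n$ has a limit $f_j^\infty$. It is bounded in $x$, and $e^{i\Theta_j^U}f_j^\infty$ solves the system for $U$. As above, $g_k^Uf_j^\infty=0$ for $k\ne j$. So $f_j^\infty$ is a multiple of $f_j^U$. The same argument applies to $g$. ∎

### 3.3 Positivity and Hardy space bounds

**Lemma 3.3.** *For $\lambda\in\mathbb C^+$, the number $a_2$, the first component of $f_2$ and the last component of $g_2$ are nonzero. Moreover,*
$$R:=\operatorname{Re}\big(J(I-2P_2)\big)=(I-P_2)^*J(I-P_2)-P_2^*JP_2>0.$$
*The matrix $P_2(z;i)$ is bounded in terms of $\sup(|q|+|r|)$ alone.*

*Proof.* The solutions decaying exponentially at $+\infty$ form a plane $\Pi_+$, which is $\ker g_2$. Those decaying at $-\infty$ form the line $\Pi_-$ spanned by $f_2$. By (3.2), $Y^*JY$ equals $2\operatorname{Im}\lambda\int_x^\infty|\psi|^2$ on $\Pi_+$, and $-2\operatorname{Im}\lambda\int_{-\infty}^x|\psi|^2$ on $\Pi_-$. Hence $\Pi_\pm$ are transversal, $a_2\ne0$ and $R>0$.

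If $Y^*JY<0$, the first component of $Y$ is nonzero. Apply this to $f_2(\lambda)$ and $f_2(\bar\lambda)$.

At $\lambda=i$, the integral of $|\psi|^2$ over a unit interval adjacent to $x$ is at least $c|Y(x)|^2$, by compactness. So the transversality is uniform. ∎

It follows that $\mathcal Z\subset\mathcal S$. By the Herglotz representation, $P_2\in\mathcal N^+$ and $P_2=O((1+|\lambda|^2)/|\operatorname{Im}\lambda|)$, and the boundary values of $R$ are locally integrable. These bounds are uniform in $z$.

**Lemma 3.4.** *Put $\mu_j=f_j/a_2$ and $\nu_j=g_j/a_2$. Let $D$ be a small disc centered at $\lambda_0\in\mathbb R$. Then $\mu_j(z)$ and $\nu_j(z)$ are bounded in $\mathcal H^2(D^\pm)$ uniformly in $z$. This holds for all $j$ if $0<|\lambda_0|<2$, and for $j=m$ if $|\lambda_0|=2$.*

*Proof.* We have $\nu_j(\lambda)=\mu_j(\bar\lambda)^*J/p'_j$, and $Y(x)\mapsto\overline{Y(-x)}$ exchanges the half-planes. It therefore suffices to treat $\mu_j$ in $D^+$. We may also truncate the coefficients, provided that the bounds are uniform.

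For $\lambda\in(-2,2)$, a solution equals $\sum c_k^\pm e^{i\xi_kx}e_k$ near $\pm\infty$. Here $p_1',p_3'>0>p_2'$. Since $Y^*JY$ is constant,
$$F(Y):=p_1'|c_1^+|^2+p_3'|c_3^+|^2+|p_2'||c_2^-|^2=p_1'|c_1^-|^2+p_3'|c_3^-|^2+|p_2'||c_2^+|^2.$$
The boundary values of $\Pi_+$ and $\Pi_-$ are $\{c_2^+=0\}$ and $\{c_1^-=c_3^-=0\}$. Split a solution as $v=v_++v_-$ with $v_\pm\in\Pi_\pm$, and evaluate $v_\pm^*JY$ at $\pm\infty$. Cauchy–Schwarz gives
$$|v^*JY|^2\le F(Y)\,v^*Rv.\tag{3.6}$$

For $j=2,m$, the only nonzero amplitude of $\mu_j$ among $c_1^-,c_2^+,c_3^-$ is the $j$th, and it has modulus one. So $F(\mu_j)=|p_j'|$. In particular $|a_2|^{-1}=|c_2^-(\mu_2)|\le1$.

The solution $\mu_o$ has a single amplitude at $+\infty$, of modulus $|a_2|^{-1}$. Evaluating $\mu_2^*J\mu_o$ at both ends gives $|p_2'c_2^-(\mu_o)|=|p_o'c_o^+(\mu_2)|$. Hence $F(\mu_o)\le2p_o'$.

For $|\lambda|>2$, the solution $\mu_m$ is bounded and has unit amplitude. It is $J$-orthogonal to $\Pi_-$, and the form $J$ on $\Pi_+$ is $p_m'|c_m^+|^2$. So (3.6) holds with $F=p_m'$.

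In all cases $|\mu_j|^2\le C|R|$ on $I=2D\cap\mathbb R$. For truncated coefficients $\mu_j$ is meromorphic in $\sigma$ near $I$; note that $\Theta_m$ is regular at $\lambda=\pm2$. Integrability excludes poles on $I$, so $\mu_j$ is continuous up to $I$.

Let $h$ be the Poisson integral of $1_I\log^+|\mu_j|$. Extend $(\log|\mu_j|-h)^+$ by zero to the lower half of $2D$. This function is subharmonic, and it is $O(d^{-k})$ by (F2) applied to $a_2$. By (F1) it is uniformly bounded on $D$. Jensen's inequality now bounds $|\mu_j|^2$ on $D^+$ by a constant times the Poisson integral of $1+1_I|\mu_j|^2$. This is the required harmonic majorant. ∎

## 4. The radiation disappears

In §§4–8 we fix $z_n=(x_n,t_n)$ with $t_n\to\infty$. Passing to a subsequence, we assume that:

- the translates of $(q,r)$ converge to a solution $U$;
- $\mu_j(z_n)\to\mu_j^\infty$ and $\nu_j(z_n)\to\nu_j^\infty$ off the axes;
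- $z_n/|z_n|\to\omega=(\omega_x,\omega_t)$.

Put $c=\omega_x/\omega_t$ and $S_j=\nu_j\mu_j\not\equiv0$. The function $S_j$ does not depend on $z$. By Lemma 3.2,
$$P_j^U:=P_j^U(0)=\mu_j^\infty\nu_j^\infty/S_j.$$
By (3.3), locally uniformly away from $\lambda=\pm2$,
$$\Theta_j(z_n)/|z_n|\to\phi_j:=\omega_x\xi_j+\omega_t\xi_j^2.$$
The $\Theta_j$ are real on $(-2,2)$. So if $\phi_k'(\lambda_0)>\phi_j'(\lambda_0)$ at a point $\lambda_0\in(-2,2)$, then for a small disc $D$ about $\lambda_0$ and large $n$,
$$\operatorname{Im}(\Theta_k-\Theta_j)(z_n)\ge c_0|z_n|\operatorname{Im}\lambda\quad\text{in }D^+,\qquad c_0>0.\tag{4.1}$$

**Proposition 4.1.** *For a.e. $\lambda\in(-2,2)$ and each $j$, we have $P_j^U(\lambda+i0)=P_j^U(\lambda-i0)$.*

*Proof.* Outside a finite set, the three numbers $\phi_j'(\lambda_0)$ are distinct. Fix such a $\lambda_0\ne0$, and let $j$ give the smallest. Superscripts $\pm$ denote boundary values on $D\cap\mathbb R$.

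The determinant of the $\mu_k(0)$ is a nonzero function of bounded type, so the $\mu_k^+(0)$ form a basis almost everywhere. Write $\mu_j^-(0)=\sum b_k\mu_k^+(0)$ with measurable $b_k$. Applying $e^{-i\Theta_j(z_n)}T(z_n,0)$ gives
$$\mu_j^-(z_n)=b_j\mu_j^+(z_n)+\sum_{k\ne j}b_k\,e^{i(\Theta_k-\Theta_j)(z_n)}\mu_k^+(z_n).$$
By Lemma 3.4 and (4.1), the functions $e^{i(\Theta_k-\Theta_j)}\mu_k$ at $z_n$ are bounded in $\mathcal H^2(D^+)$ and tend to zero locally uniformly. Take weak $L^2$ limits on sets where the $b_k$ are bounded. We get $\mu_j^{\infty,-}=b_j\mu_j^{\infty,+}$ almost everywhere.

Both vectors are nonzero almost everywhere, since $S_j\not\equiv0$. So the two boundary values of $P_j^U$ have the same range. By (3.4) they also have the same kernel.

For the index with the largest $\phi_j'$, exchange the half-planes. The third projection is determined by $\sum P_j^U=I$. ∎

**Corollary 4.2.** *The limit $U$ has the following properties.*

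*(a) For a.e. real $\lambda$ and each real root $\xi_j$, we have $p_j'JP_j^U\ge0$ and $|P_j^U|\le|R^U|\in L^1_{\rm loc}(d\lambda)$.*

*(b) $P_2^U$ is holomorphic across $(-2,2)$.*

*(c) On compact subsets of $(-2,2)$, $P_2^U(z)$ and $T^U(z,z')$ are bounded uniformly in $z,z'$.*

*Proof.* On $(-2,2)$ the projections are now $J$-selfadjoint. The matrices $JP_1^U$, $-JP_2^U$, $JP_3^U$ are nonnegative by the signs of $J$ on $\Pi_\pm$, and their sum is $R^U$. For $|\lambda|>2$, the two nonreal roots are conjugate, so (3.4) gives $JP_m^U=R^U$. This proves (a), and (b) follows from (F3).

For (c), apply (F1) to $|P_2^U(z)|\le C/|\operatorname{Im}\lambda|$. On $(-2,2)$ the positive form $R^U=J(I-2P_2^U)$ is then bounded, and so is its inverse $JR^UJ$. The transfer matrix preserves this form. ∎

## 5. Only one velocity survives

We have $\phi_3-\phi_1=2\sqrt3(\omega_x\cos\sigma+\omega_t\sin2\sigma)$, and therefore
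$$\operatorname{Im}(\phi_3-\phi_1)=2\sqrt3\sinh\sigma_2\,(2\omega_t\cos2\sigma_1\cosh\sigma_2-\omega_x\sin\sigma_1).\tag{5.1}$$
Let $\Gamma_c=\{\lambda\in\mathcal S:c(\lambda)=c\}$. It is empty unless $2<|c|<\infty$. In that case it is a bounded arc from a real point with $|\lambda|>2$ to an excluded endpoint $\lambda_c\in(-2,2)\setminus\{0\}$.

The equation $\phi_3'=\phi_1'$ reads $\omega_x\sin\sigma=2\omega_t\cos2\sigma$. It forces $\sin\sigma$, and hence $\lambda$, to be real. In $(-2,2)\setminus\{0\}$ its only possible solution is $\lambda_c$.

**Lemma 5.1.** *Consider any solution as in §3. Let $|\zeta_n-\zeta_n'|\to\infty$, and define $\phi_j$ by the limiting direction of $\zeta_n-\zeta_n'$. Let $\{j,k\}=\{1,3\}$, and let $\operatorname{Im}(\phi_k-\phi_j)>0$ on an open set $\Omega\subset\mathbb C^+$. Then every limit of $M_j(\zeta_n,\zeta_n')$ extends holomorphically to $\Omega$, with local bounds depending only on $\Omega$ and (3.5).*

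*Proof.* Put $\Delta_j=\Theta_j(\zeta_n)-\Theta_j(\zeta_n')$. The function
$$F_n=e^{-i\Delta_j}T(\zeta_n,\zeta_n')(I-P_2(\zeta_n'))=M_j+e^{i(\Delta_k-\Delta_j)}M_k\tag{5.2}$$
is holomorphic in $\mathbb C^+$. The exponential on the right tends to zero in $\Omega$. By (3.5) and (F1), applied to $\log^+|F_n|$, the family is normal there. ∎

**Proposition 5.2.** *The $P_j^U$ continue holomorphically to every point of $\overline{\mathbb C^+}\setminus(\overline{\Gamma_c}\cup i\mathbb R\cup\{\pm2\})$.*

*Proof.* Let $\lambda_0$ be such a point.

*Case 1: $\lambda_0$ is not real.* By (5.1), Lemma 5.1 applies near $\lambda_0$ to $(z_n,0)$, for $j=1$ or $j=3$. So $L=\lim F_n=\mu_j^\infty\nu_j(0)/S_j$ is holomorphic there. Hence so is
$$G_n=L\,e^{i\Theta_j(z_n)}T(0,z_n)=\mu_j^\infty\nu_j(z_n)/S_j.$$
These functions obey (3.5), so they form a normal family. Their limit is $P_j^U$. The remaining projection is $I-P_2^U-P_j^U$.

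*Case 2: $\lambda_0$ is real and $|\lambda_0|>2$.* Label the roots holomorphically near $\lambda_0$. The three values $\operatorname{Im}\phi$ at $\lambda_0$ are $s,0,-s$, and $s\ne0$ because $c(\lambda_0)\ne c$. Let $j$ give the smallest. Repeat Case 1 with $F_n=e^{-i\Theta_j(z_n)}T(z_n,0)$. The conjugate root is handled by (3.4), and the real root by subtraction.

*Case 3: $\lambda_0\in(-2,2)$.* Choose $\{j,k\}=\{1,3\}$ so that (4.1) holds. The functions (5.2) lie in $\mathcal N^+(D^+)$. By Lemma 3.4, they become bounded in $\mathcal H^1$ after multiplication by a fixed bounded function that cancels the denominators $S_1,S_3$. So $L\in\mathcal N^+$ by (F4). Then $G_n\in\mathcal N^+$, and (F4) gives $P_j^U\in\mathcal N^+(D^+)$. Conclude with (3.4), Proposition 4.1, Corollary 4.2 and (F3). ∎

## 6. No multiple poles and no singular inner factors

The argument of §5 says nothing at $\lambda_c$, where $a$ may have a singular inner factor. There we use a Wronskian, as in the proof of the Mason–Stothers theorem.

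**Proposition 6.1.** *The poles of the $P_j^U$ on $\Gamma_c$ are simple, and $P_m^U$ is holomorphic at $\pm2$. The poles $\lambda_k\in\Gamma_c\cap\mathbb C^+$ satisfy $\sum\operatorname{Im}\lambda_k<\infty$. With $\mathfrak b(\lambda)=\prod(\lambda-\lambda_k)/(\lambda-\bar\lambda_k)$, the functions $\mathfrak bP_j^U$ are bounded in $\mathbb C^+$ near $\lambda_c$.*

*Proof.* Real poles are simple because $P_2^U=O(1/|\operatorname{Im}\lambda|)$. We treat two further cases together.

(I) *$\lambda_0\in\{\pm2,\lambda_c\}$.* Call a holomorphic function on $D^+$ *slow* if it is $O((\operatorname{Im}\lambda)^{-k})$ for some $k$. Put
$$\tau(F)=\limsup_{y\downarrow0}\,y\log|F(\lambda_0+iy)|,\qquad\iota=0.$$

(II) *$\lambda_0\in\Gamma_c\cap\mathbb C^+$.* Call $F$ slow if it is holomorphic and bounded near $\lambda_0$. Let $\tau(F)$ be the order of its pole at $\lambda_0$, negative for a zero. Put $\iota=1$.

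For vectors and matrices, $\tau$ is the maximum over the entries. In both cases:

1. On nonzero quotients of slow functions, $\tau$ is finite, $\tau(FG)=\tau(F)+\tau(G)$, and $\tau(F+G)\le\max(\tau(F),\tau(G))$.
2. If $F$ is slow, then $\tau(F)\le0$ and $\tau(F')\le\tau(F)+\iota$.
3. If the $F_n$ are uniformly slow and $F_n\to F$, then $\tau(F)\le\sup\tau(F_n)$.

In case (II) this is elementary. In case (I), put $\zeta=-1/(\lambda-\lambda_0)$. A slow function has polynomial growth in a half-plane $\operatorname{Im}\zeta>C$, and $\tau$ is its mean type [dB, Ch. 1]. This gives 1. The Phragmén–Lindelöf bound $|F|\le C'|\zeta|^{2k}e^{\tau(F)(\operatorname{Im}\zeta-C)}$, in which $C'$ depends only on the slow bound, gives 2 and 3.

We claim that
$$\tau(P_m^U)\le\iota.\tag{6.1}$$
Write $\mu,\nu,S$ for $\mu_m,\nu_m,S_m$, so that $S=a_o/a_2$. These functions and $P_2$ are slow, uniformly in $z$. Let $\delta$ be the first component of $f_2$, and $\tilde\delta$ the last component of $g_2$. Then
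$$\eta=\nu\times(\text{row 1 of }P_2)=-\frac{\delta f_o}{\varpi a_2},\qquad\tilde\eta=\mu\times(\text{column 3 of }P_2)=-\frac{\varpi\tilde\delta g_o}{a_2}$$
are also uniformly slow. We have $\eta\times(\text{column 3 of }P_2)=-(P_2)_{13}\,\nu$. The function $-(P_2)_{13}$ has positive real part, so its $\tau$ is zero. With the analogous identity for $\tilde\eta$, this gives
$$\tau(\nu)\le\tau(\eta),\qquad\tau(\mu)\le\tau(\tilde\eta).\tag{6.2}$$
The same inequalities hold for the limits along $z_n$.

By (3.4),
$$S\,e^{-i\Theta_m(z_n)}T(z_n,0)(I-P_2(0))=\mu(z_n)\nu(0)+E_n\,\eta(z_n)\tilde\eta(0),\tag{6.3}$$
where
$$E_n=\frac{a_2\,e^{i(\Theta_o-\Theta_m)(z_n)}}{\delta(z_n)\tilde\delta(0)}=\frac{e^{6it_n-2i\Theta_m(z_n)}}{(T(z_n,0)P_2(0))_{13}}.$$
The second expression shows that $1/E_n$ is slow for each $n$. In the first, apply (F2) to the zero-free functions $a_2$, $\delta$ and $p_2'\tilde\delta$. It shows that $E_n'/(|z_n|E_n)$ is uniformly slow and tends to $i(\phi_o-\phi_m)'$. This limit has $\tau=0$; in case (II) it does not vanish at $\lambda_0$.

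Multiply (6.3) on the left and right by constant vectors. Choose them generically, so that they preserve $\tau$ of $\mu^\infty,\eta^\infty,\nu(0),\tilde\eta(0)$. We get a scalar identity $SH_n=X_n+E_nZ_n$, where $H_n$ is slow for each $n$. Consider
$$W_n=X_nZ_n'-X_n'Z_n+\frac{E_n'}{E_n}X_nZ_n=\frac{X_n(SH_n)'-X_n'SH_n}{E_n}.$$
Since $\mu(z_n)=e^{-i\Theta_m}T\mu(0)$, the last expression gives
$$\tau(W_n)\le\tau(\mu(0))+\tau(\nu(0))+\tau(S)+\iota.$$
The first expression shows that $W_n/|z_n|$ is uniformly slow and tends to $i(\phi_o-\phi_m)'X_\infty Z_\infty$. By property 3,
$$\tau(\mu^\infty)+\tau(\nu(0))+\tau(\eta^\infty)+\tau(\tilde\eta(0))\le\tau(\mu(0))+\tau(\nu(0))+\tau(S)+\iota.$$
With (6.2) this gives $\tau(\mu^\infty)+\tau(\nu^\infty)-\tau(S)\le\iota$, which is (6.1).

In case (II), the pole is therefore simple.

In case (I), $P_m^U$ is of bounded type in $D^+$, so its poles satisfy the Blaschke condition. There are no poles near $\pm2$. By Proposition 5.2, $\mathfrak bP_m^U$ continues across the real axis near $\lambda_0$, except possibly at $\lambda_0$. A singular inner factor in its denominator could thus only be an atom at $\lambda_0$, and (6.1) excludes this. So $\mathfrak bP_m^U\in\mathcal N^+(D^+)$ for small $D$.

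At $\pm2$, apply Corollary 4.2(a) and (F3). Near $\lambda_c$ the boundary values are bounded by Corollary 4.2, so $\mathfrak bP_m^U$ is bounded. Finally, $P_o^U=I-P_2^U-P_m^U$. ∎

## 7. No high-frequency modes

The imaginary axis carries the growing and decaying modes of (1.1). In this section and the next, all objects belong to $U$, and we drop the superscript. Here we use that $U$ is bounded in $L^2$ for all real $t$.

**Proposition 7.1.** *The $P_j$ are holomorphic at every point of $i\mathbb R$.*

*Proof.* By (3.4) and Corollary 4.2(b), it suffices to treat $P_1$ on $i[0,\infty)$. Fix $0<\varepsilon<1$. By averaging, there is $y_n\in[n,2n]$ with
$$\int_{-\varepsilon n}^{\varepsilon n}(q^2+q_x^2+q_{xx}^2+r^2)(y_n,t)\,dt\le C\varepsilon.$$
Put $\zeta_n^\pm=(y_n,\pm\varepsilon n)$. Along a subsequence, define
$$L_+=\lim M_1(\zeta_n^+,0),\qquad L_-=\lim M_1(0,\zeta_n^-),\qquad s_\varepsilon=\lim\tilde e_1M_1(\zeta_n^+,\zeta_n^-)e_1.$$
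The definition of $M_1$ gives
$$L_-e_1\tilde e_1L_+=s_\varepsilon P_1.\tag{7.1}$$

All three directions have $\omega_t>0$, and the last is vertical. By (5.1) and Lemma 5.1, $L_\pm$ are holomorphic near $i(0,\infty)$. Likewise $s_\varepsilon$ is holomorphic in $\mathbb C^+$, with local bounds independent of $\varepsilon$.

In the first quadrant, $\operatorname{Im}\xi_1^2$ is strictly smaller than $\operatorname{Im}\xi_2^2$ and $\operatorname{Im}\xi_3^2$. There, $s_\varepsilon$ is also the limit of $e^{-i\Delta_1}\tilde e_1T(\zeta_n^+,\zeta_n^-)e_1$. Lemma 3.1, applied to the $t$-equation on the vertical segment, gives $s_\varepsilon=1+O(\sqrt\varepsilon)$ for fixed $\lambda$. By Vitali's theorem, $s_\varepsilon\to1$ locally uniformly in $\mathbb C^+$. So (7.1) shows that $P_1$ is holomorphic on $i(0,\infty)$.

Now $P_1$ is holomorphic in $2D\setminus\{0\}$ for a small disc $D$ about $0$. For each of our three pairs of endpoints, the functions (5.2) are holomorphic near $0$. They are uniformly bounded on the real diameter, by Corollary 4.2. Since $(\phi_3-\phi_1)'(0)>0$, the exponential in (5.2) has modulus at most one in an upper half-disc.

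Apply (F1) to $(\log|F_n|-C)^+$, extended by zero below the axis. We find that $L_\pm$ are bounded in some upper half-disc, and that $|s_\varepsilon|\le C$ in $D^+$ with $C$ and $D$ independent of $\varepsilon$.

By (7.1), $s_\varepsilon P_1$ is bounded in $D^+$. Its values on $\partial D^+\setminus\{0\}$ are bounded independently of $\varepsilon$, by Corollary 4.2. The maximum principle and $\varepsilon\to0$ show that $P_1$ is bounded in $D^+$. By (3.4), the singularity at $0$ is removable. ∎

## 8. The limit is a packet

We now regard $P$ and $M$ as functions of the root $\xi$. Put $N(\xi)=p'(\xi)P(0;\xi)J$ and $F^\#(\xi)=F(\bar\xi)^*$. Let $E=\{\xi_1(\lambda_c),\xi_3(\lambda_c)\}$ if $2<|c|<\infty$, and $E=\emptyset$ otherwise.

**Step 1: the remaining points.** Near $\xi=\pm1$ we have $P=O(1/|\operatorname{Im}p(\xi)|)$, by Lemma 3.3 and Proposition 6.1. By (F1), the isolated singularity is at most a pole. By Corollary 4.2(a), $N$ is locally integrable on $\mathbb R$. So it has no real poles.

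For large $|\xi|$, the function $M(z,0;\xi)=e^{-i\Theta}T(z,0)P(0)$ is holomorphic. It is polynomially bounded by (3.5) and (F1). Along a suitable curve to infinity, $p'M_{13}\to1$ by §3.2. Hence
$$p'(\xi)M(z,0;\xi)_{13}\ \text{ is holomorphic at }\infty\text{, with value }1.\tag{8.1}$$

Thus $N=N^\#$ is meromorphic on $\hat{\mathbb C}\setminus E$, has rank one, and is nonnegative on $\mathbb R$. Its poles in $\mathbb C^+$ are simple. They consist of pairs $\xi_1(\lambda_k),\xi_3(\lambda_k)$ with $\lambda_k\in\Gamma_c\cap\mathbb C^+$, and at most one point $\xi_s$ with $\lambda_s=p(\xi_s)\in\Gamma_c\cap\mathbb R$. By Lemma 3.2, all these parameters lie in the discrete spectrum $\mathcal Z$ of the original solution.

Let $\mathcal B$ be the Blaschke product in $\xi$ that vanishes at these poles. Near $E$, the ratio $\mathcal B/(\mathfrak b\circ p)$ is a product of factors $1+O(\operatorname{Im}\lambda_k)$, so it is bounded above and below. By Proposition 6.1, $\mathcal BN$ is polynomially bounded in $\mathbb C^+$.

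**Step 2: factorization.** Divide the first column of $\mathcal BN$ by the greatest common inner divisor of its entries, and by the outer function of modulus $\sqrt{N_{11}}$. Call the result $Y$. It lies in $\mathcal N^+$, has no zeros in $\mathbb C^+$, and satisfies $YY^*=N$ on $\mathbb R$.

Define the row $Y^\#$ in $\mathbb C^+$ by $N=YY^\#$. Since the entries of $Y$ are coprime, $\mathcal BY^\#\in\mathcal N^+$. On $\mathbb R$ we have $Y^\#=Y^*$. By (F3), $Y$ extends meromorphically to $\hat{\mathbb C}\setminus E$, consistently with the notation $\#$. Multiply it by a unimodular constant so that its first component equals $1$ at $\infty$.

Let $\psi(z;\xi)=e^{i\theta}\chi(z;\xi)$ be the first component of $T(z,0)Y(\xi)$. By (8.1), $\chi$ is holomorphic at $\infty$ with value $1$. The functions $\chi$ and $\mathcal B\chi^\#$ are bounded in $\mathbb C^+$.

**Step 3: residues.** Since $\sum P_j=I$, the residues of $N$ at the roots over one $\lambda$ add up to zero. Let $\rho(\xi)$ be the residue of $Y^\#$.

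Over $\lambda_k$ we get $Y(\xi_1)\rho(\xi_1)+Y(\xi_3)\rho(\xi_3)=0$. So for some $\gamma_k\ne0$,
$$Y(\xi_1)+\gamma_kY(\xi_3)=0,\qquad\rho(\xi_3)=\gamma_k\rho(\xi_1).\tag{8.2}$$

Over $\lambda_s$, the matrix $Y\rho$ is skew-Hermitian. So $\rho(\xi_s)=iC_sY(\xi_s)^*$ with $C_s$ real and nonzero. Near $\lambda_s$,
$$J(I-2P_2)\sim\frac{2iC_s\,JY(\xi_s)Y(\xi_s)^*J}{\lambda-\lambda_s}.$$
Thus $R>0$ forces $C_s>0$. Put $\gamma_s=\sqrt{C_s}$, and define $\varphi_k,\varphi_s$ with these constants as in §1.

**Step 4: a reproducing kernel.** Fix $z=(x,t)$. By the Paley–Wiener theorem there is $\kappa\in L^2(x,\infty)$ with
$$\psi(z;\xi)=e^{i\theta(x,t;\xi)}-\int_x^\infty\overline{\kappa(y)}\,e^{i\theta(y,t;\xi)}dy,\qquad\xi\in\mathbb C^+.\tag{8.3}$$
Embed the span of the $\varphi$'s in $L^2(x,\infty)\oplus\mathbb C$, the second coordinate being the coefficient of $\varphi_s$. The squared norm is the denominator in (1.2). Put $\hat\kappa=(\kappa,\gamma_s\overline{\psi(z;\xi_s)})$. (Omit the second coordinate if there is no $\xi_s$.) By (8.2) and (8.3),
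$$\langle\varphi,\hat\kappa\rangle=\varphi(x,t)\quad\text{for every }\varphi\text{ in the span.}\tag{8.4}$$

Fourier inversion and contour deformation give
$$\kappa(y)=-\frac1{2\pi}\oint_{\mathcal C}\chi^\#(\xi)e^{i\xi(y-x)}d\xi.$$
Here $\mathcal C$ consists of the boundaries of small upper half-discs centered at $E$, and small circles around the remaining poles.

Insert in the integrand the factor $\mathfrak b_n(p(\xi))$, where $\mathfrak b_n$ is the product of the factors of $\mathfrak b$ with $k>n$. Call the result $\kappa_n$. The new integrand is bounded inside $\mathcal C$, apart from finitely many poles. Also $\psi^\#$ is $Y^\#$ times a column that is entire in $\lambda$. So the residue theorem and Step 3 show that $\kappa_n$ lies in the span, and that its coefficient of $\varphi_s$ is $\mathfrak b_n(\lambda_s)\gamma_s\overline{\psi(z;\xi_s)}$.

On $\mathcal C$ we have $\mathfrak b_n\circ p\to1$ boundedly almost everywhere. Use Plancherel's theorem on the real segments, and the integrability of $(\operatorname{Im}\xi)^{-1/2}$ on the arcs. We get $\kappa_n\to\hat\kappa$ in norm, and $\kappa_n(x)\to\kappa(x)$. By (8.4),
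$$K(x,t)=\|\hat\kappa\|^2=\kappa(x).$$

Now (8.3) gives $\chi=1-iK/\xi+O(\xi^{-2})$. By (3.2), $\chi_t=2\xi\chi_x-i\chi_{xx}-iq\chi$. Its constant term at $\xi=\infty$ gives $q=-2K_x$. This proves Theorem A(a). ∎

The Jost functions $f,g$ never vanish, so the zeros of $a^U$ are exactly the poles of $P=fg/a^U$. Thus the discrete spectrum of $U$ consists of its parameters, each with multiplicity one.

## 9. Proof of Theorem A(b) and (c)

Given $t_n\to\infty$, choose $x_n^1,x_n^2,\dots$ inductively, passing to subsequences. Require $x_n^l$ to diverge from the earlier sequences. Require also that the limit $U^l$ at $(x_n^l,t_n)$ have $|U^l(0)|$ at least half the supremum available at that stage. Stop if this supremum is zero.

By Fatou's lemma, $\sum\|U^l(\cdot,0)\|_{H^1}^2<\infty$, so the suprema tend to zero. Along a diagonal subsequence, every nonzero limit is therefore located at bounded distance from some $x_n^l$. After subtracting any finite set of profiles, the upper limit of the sup norm is the largest sup norm of a remaining profile. This gives the decomposition in (b).

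It remains to count parameters; compare the multiplicativity of $a$ in [KV]. Let $\xi_0$ be a zero of $a$ of order $n_0$, and let $D$ be a closed disc about it with no other zero.

If the coefficients along a sequence of points tend locally to zero, Lemma 3.2 gives $f\to se$, where $s$ divides $a$. Hence there is $\delta>0$ with the following property. If $|q|+|r|\le\delta$ on $[x-1/\delta,x+1/\delta]$ at time $t$, then the first component of $f(x,t;\cdot)$ has no zero on $\partial D$. Let $W(x)$ be its winding number.

Take $L$, then $R_0$, then $n$ large. At time $t_n$, the function $W$ is defined and locally constant outside the intervals $|x-x_n^l|<R_0$, $l\le L$. It equals $0$ near $+\infty$ and $n_0$ near $-\infty$.

Near $x_n^l$ we have $f\to sf^{U^l}$. This limit tends to $se$ on the right and to $sa^{U^l}e$ on the left. So, crossing the $l$th interval leftwards, $W$ increases by $\operatorname{ord}_{\xi_0}a^{U^l}$. Therefore
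$$n_0=\sum_{l\le L}\operatorname{ord}_{\xi_0}a^{U^l}$$
for all large $L$. This proves (b).

For (c), every nonzero limit has a single parameter. A space-time translation multiplies the constant $\gamma$ of a breather by $e^{i(\theta_3-\theta_1)}$, and $\theta_3-\theta_1:\mathbb R^2\to\mathbb C$ is a linear isomorphism. So every limit with parameter $\lambda_k$ is a translate of $Q_k$, with time shift in a fixed bounded interval. For solitons a spatial shift suffices.

Let $U_k$ be the pair $(q,r)$ of $Q_k$. Choose $(x_k(t),s_k(t))$, with $s_k$ in that interval, to minimize
$$\sup_xe^{-|x|}\big|(q,r)(x+x_k,t)-U_k(x,s_k)\big|$$
up to an error $1/t$. By (b), along any subsequence as above, $x_k(t_n)$ stays at bounded distance from the unique profile with parameter $\lambda_k$. By (a), $x_k(t)/t\to c(\lambda_k)$.

Finally, for each $\varepsilon>0$, only finitely many $\lambda_k$ occur in limits of size at least $\varepsilon$. Otherwise, since the set of limits is compact, there would be limits with distinct parameters converging to a nonzero limit. By Lemma 3.2 and Hurwitz's theorem, their parameters would converge to a point of $\mathcal Z$. But the zeros of $a$ are isolated. This proves (c). ∎

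## 10. Proof of Theorem B

We use the following facts from [CL1, CL2], summarized in [CL3, §§2–3], in our variables. Let $\xi=k+1/k$ with $|k|>1$.

- The entry $\chi=n_3$ of their Riemann–Hilbert solution is the first component of a vector $h(z;k)$. Here $e^{i\theta}h$ solves (3.1), $h$ is bounded in $x$, and $h\to e(\xi)$ as $x\to+\infty$. Consequently $P=hh^\#J/p'$.
- The function $h$ is meromorphic off the two rays $\Sigma=\{|k|>1,\ \arg k=-\frac\pi6\text{ or }\frac{5\pi}6\}$. It has finitely many fixed poles. At infinity, $\chi$ and $k^{-2}h$ equal their free limits up to $O(1/k)$.
- Under (iii), the jump on $\Sigma$ is $h_+-h_-=\varrho\,h(e^{-2\pi i/3}k)$. Here $|\varrho|\le\varrho_0(k)e^{-t(|k|-1)}$, with $\varrho_0$ bounded and rapidly decreasing.
- Under (i) and (ii), the relevant boundary values of $s_{11}$ are bounded away from zero. They have at most simple poles at the sixth roots of unity.

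**Step 1: uniform bounds.** The idea comes from the bounds of Lundina and Marchenko for reflectionless potentials [Ma]. Choose a polynomial $w$ in $1/k$ with $w(\infty)=1$. Let it vanish at the poles of $h$, at the two endpoints of $\Sigma$, to high order at the sixth roots of unity, and nowhere else.

Put $\Sigma'=e^{-2\pi i/3}\Sigma$. The jump of $w\chi$ is a coefficient times the values of $w\chi$ on $\Sigma'$. As $t\to\infty$ this coefficient tends to zero uniformly in $x$ and $k$, with any polynomial weight in $k$.

Write $w\chi-1$ as a Cauchy integral over the unit circle $\mathbb T$ and $\Sigma$. Estimate it in $L^2(\Sigma')$ and absorb the small term. For large $t$, the density then has $L^2$ norm at most $C(1+\|w\chi\|_{L^2(\mathbb T)})$, with any polynomial weight. The same bound holds for each coefficient in the expansion of $\chi$ at infinity.

Inequality (3.6) extends to integrable coefficients by truncation. On $\mathbb T$, the vector $h_j$ is a multiple of $\mu_j$, and the factor has modulus $|a_2|$ or $|a_2/s_{11}|$. Hence
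$$\|w\chi\|_{L^2(\mathbb T)}^2\le C\int_{-2}^2R_{33}\,d\lambda,\qquad\|wh\|_{L^2(\mathbb T)}^2\le C\int_{-2}^2|R|\,d\lambda.$$

Let $\Lambda=1+\|q(t)\|_\infty^{1/2}+\|r(t)\|_\infty^{1/3}$. Rescale $x$ by $\Lambda$ in the proof of Lemma 3.3. This gives $R_{33}(i\Lambda^3)\le C\Lambda^{-2}$. Since $R_{33}$ is positive and harmonic, $\int_{-2}^2R_{33}\le C\Lambda$.

The Riccati expansion $-i\psi_x/\psi=\xi+\frac q{2\xi}+\frac{r+iq_x}{4\xi^2}+\cdots$ and the identity $h^\#Jh=p'$ give
$$\chi\chi^\#=1-\frac q{2\xi^2}-\frac r{2\xi^3}+O(\xi^{-4})\qquad(\xi\to i\infty).\tag{10.1}$$
Therefore $\|q\|_\infty+\|r\|_\infty\le C\Lambda$, and $\Lambda$ is bounded. By Lemma 3.3, $wh$ is then bounded in $L^2(\mathbb T)$. The Cauchy representation above now holds for $wk^{-2}h$ with uniform bounds, and its density on $\Sigma$ tends to zero.

**Step 2: the limit.** Let $t_n\to\infty$ and $x_n/t_n\to c$ with $|c|\le2M$. Along a subsequence, $h(z_n)\to h^\infty$, where $wk^{-2}h^\infty\in\mathcal H^2(|k|>1)$. The expansion coefficients at infinity also converge.

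The proofs of Proposition 4.1 and Corollary 4.2(a) apply with $\mu_j,\Theta$ replaced by $h_j,\theta$. So $N=h^\infty h^{\infty\#}$ has equal and integrable boundary values on the interval $-2<\xi<2$. By (F3) it continues across this interval. At $\xi=\pm2$ it has polynomial growth by (F1), and integrability removes the singularity.

No point of the discrete spectrum has velocity $c$. Cases 1 and 2 of Proposition 5.2 therefore remove the poles. Here normality follows from the maximum principle, since the $M_j$ are uniformly bounded on small circles around the poles.

Thus $N_{11}\equiv1$, and (10.1) gives $q(z_n)\to0$. ∎

## 11. Proof of Theorem C

KdV is globally well-posed in $L^2$, with conserved norm [B]. The $H^1$ norm stays bounded if it is initially finite. The Lax pair is
$$-\psi_{xx}-q\psi=\lambda\psi,\qquad\psi_t=q_x\psi+(4\lambda-2q)\psi_x.$$
We use $Y=(\psi,-i\psi_x)^\top$, the $2\times2$ antidiagonal matrix $J$, and
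$$p(\xi)=\xi^2,\quad e=(1,\xi)^\top,\quad\Theta=\xi x+4\xi^3t+\frac\alpha{2\xi},\quad d\alpha=q\,dx-(3q^2+q_{xx})\,dt.$$
Smooth averaging over an interval of length $t^{2/3}$ gives $\alpha=O(1+|x|^{1/2}+t^{1/3})$. This replaces (3.3).

**Direct theory.** The first identity in (3.2) is unchanged. There are two roots, $\xi_2=-\sqrt\lambda$ and $\xi_3=\sqrt\lambda$, and there is no middle root. In Lemma 3.1 we have $V_{jk}=q/(2\xi_j)$, so $\epsilon\le C|\lambda|^{-1/2}|\operatorname{Im}\lambda|^{-1}$. Thus the Jost functions exist, depend continuously on $q\in L^2$, and satisfy (3.5). Here $a_2=a_3=a$.

Lemma 3.2 holds for weak convergence in $L^2$, since this implies convergence of the transfer matrices in $x$. Lemma 3.3 needs only local $L^2$ bounds. Lemma 3.4 holds for all $\lambda_0>0$, because $\mu_j=f_j/a$ has one incoming amplitude, of modulus one.

The zeros of $a$ are the negative eigenvalues. They are simple, because $P_2=O(1/|\operatorname{Im}\lambda|)$.

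To define $T(z,0)$, approximate $q$ by smooth solutions. Their transfer matrices $\sum e^{i\Theta_j}M_j(z,0)$ converge off the axes. By (F1) they converge locally uniformly on $\mathbb C$. So $T$ is entire, $a$ is conserved, and $e^{i\Theta(z)}f(z)=T(z,0)f(0)$.

**Limits.** Let $t_n\to\infty$, $z_n/|z_n|\to\omega$, and $q(\cdot+x_n,t_n)\rightharpoonup U$. Now $\phi_j=\omega_x\xi_j+4\omega_t\xi_j^3$, and $\phi_2'\ne\phi_3'$ on $(0,\infty)$ except at one point at most.

Proposition 4.1 and Corollary 4.2(a),(b) apply on $(0,\infty)$. So $N(x;\xi)=2\xi P^U(x;\xi)J$ is holomorphic across $\mathbb R\setminus\{0\}$ and locally integrable on $\mathbb R$.

Since $\operatorname{Im}\phi(i\kappa)=\kappa(\omega_x-4\omega_t\kappa^2)$, Case 2 of Proposition 5.2 removes every pole $\pm i\kappa_k$ with $4\kappa_k^2\ne\lim x_n/t_n$. The Herglotz bound and (F1) show that $0$ and $\infty$ are at most poles. Integrability removes the pole at $0$.

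The entry $F=N_{11}$ is even in $\xi$ and tends to $1$ at infinity. Hence
$$F(x;\lambda)=1+\frac{G(x)}{\lambda+\kappa^2}.$$
Here $G=0$ unless $\kappa=\kappa_k$ for some $k$ and $x_n/t_n\to4\kappa_k^2$. Also $G\to0$ as $|x|\to\infty$, since $P^U$ tends to the free projection.

Being a product of two solutions of the Schrödinger equation, $F$ satisfies
$$F'''+4(U+\lambda)F'+2U'F=0.$$
Comparing powers of $\lambda$ gives $G=-U/2$ and $U'''+6UU'=4\kappa^2U'$. So $U=0$, or $U=2\kappa_k^2\operatorname{sech}^2(\kappa_k(x-x_0))$ and $x_n/t_n\to4\kappa_k^2$.

**Conclusion.** Carry out §9, measuring size by $e^{-|x|}*q$, which is bounded in $H^2$. If $q_0\in H^1$, use $q$ itself. The winding number argument shows that each $\kappa_k$ occurs in exactly one profile. Define $x_k(t)$ by approximate minimization, as in §9. After the first $N$ solitons are subtracted, the upper limit of the remainder is $O(\kappa_{N+1}^2)$, or zero if no solitons remain. This tends to zero as $N\to\infty$. ∎
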